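\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\val}{\mathrm{val}}
\newcommand{\GHZ}{\mathrm{GHZ}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}

\title{A Short Proof of Parallel Repetition\\ for 3-Player Games over Binary Alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Girish, Holmgren, Mittal, Raz and Zhan showed that if a 3-player game has binary questions, binary answers and value below $1$, then its $n$-fold repetition has value at most $n^{-c}$. We give a short proof of this theorem, with the stronger bound $2^{-cn}$. The proof relies on no earlier parallel repetition theorem. It has two ingredients.

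\paragraph{A Splitting Lemma:}
A union bound and one application of the Cauchy--Schwarz inequality reduce a game to two games that accept fewer answers. As a consequence, the only possible minimal counterexample is the GHZ game. This step alone gives exponential decay, with answers of any length, on every support in $\{0,1\}^3$ except the GHZ support and its complement.

\paragraph{An Entropy Bound for the GHZ Game:}
Four applications of submodularity show that the $n$-fold repetition of the GHZ game has value at most $2^{-n/6}$.
\end{abstract}

\tableofcontents

\section{Introduction}

In a $k$-player game $\mc G$, a referee draws a random tuple of $k$ questions and sends one to each player. The players reply without communicating, and the referee accepts or rejects. The largest acceptance probability they can achieve is $\val(\mc G)$. In the repeated game $\mc G^{\otimes n}$ they receive $n$ independent question tuples at once and must win on all of them. Assuming $\val(\mc G)<1$, how fast does $\val(\mc G^{\otimes n})$ tend to $0$?

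For two players the decay is exponential \cite{Raz98}. For arbitrary games, only Verbitsky's very slow bound is known \cite{Ver96}. Between these extremes, the following results are relevant here.

\begin{enumerate}
\item Exponential decay holds for connected games \cite{DHVY17}.
\item Games with the question support of the GHZ game satisfy a polynomial bound \cite{HR20,GHMRZ21}, recently improved to $\exp(-n^{c})$ \cite{LLM26}. The GHZ game itself decays exponentially \cite{BKM23}, and so do all XOR games \cite{BM26}.
\item Girish, Holmgren, Mittal, Raz and Zhan \cite{GHMRZ22} obtained a polynomial bound for every 3-player game with binary questions and answers. The restriction on the answers was removed in \cite{GMRZ22}.
\item An analytic method covers many classes at once, with bounds of the form $1/\log\cdots\log n$ \cite{BBKLMM25}.
\end{enumerate}

The proof in \cite{GHMRZ22} sorts games by their question support. It quotes the theorems for two-player, connected and GHZ-supported games, and develops a separate method for each of three remaining supports. Later work has improved individual cases, but we know of no proof of the theorem that avoids this division.

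\subsection{Our Results}

We give a self-contained proof of the main theorem of \cite{GHMRZ22}, in a stronger form.

\begin{theorem}\label{thm:intro}
Every 3-player game $\mc G$ with questions and answers in $\{0,1\}$ and $\val(\mc G)<1$ has a constant $c>0$ such that, for all $n\ge 1$,
\[ \val(\mc G^{\otimes n})\le 2^{-cn}\le n^{-c}. \]
\end{theorem}

The proof is an induction on the set of accepted answers, with one exceptional game to be treated directly. We describe the two parts in turn.

\subsubsection{Splitting a Game}

A \emph{parity class} is the set of the four even-weight points of $\{0,1\}^3$, or the set of the four odd-weight points. On all other supports the induction needs no assumption on the answers.

\begin{theorem}\label{thm:intro-large}
Let $\mc G$ be a 3-player game with questions in $\{0,1\}$, arbitrary finite answer sets and $\val(\mc G)<1$. If the support of its question distribution is not a parity class, then $\val(\mc G^{\otimes n})\le 2^{-cn}$ for some $c>0$ and all $n\ge1$.
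\end{theorem}

This covers all three supports analyzed in \cite{GHMRZ22}. To our knowledge, the best bounds for general predicates on these supports were polynomial, except for binary answers on the support of the anti-correlation game.

\paragraph{Techniques:}
If two partial answers are never accepted together, we reduce the game to the two games in which one or the other is forbidden (Lemma~\ref{lem:split}). The closest precedent is in \cite[Sections 4 and 7.1]{GHMRZ22}. For the anti-correlation game, those authors take two samples that share one player's input, and use one sample to restrict the answers on the other. They also discard answers that are rarely used. Doubling a sample in this way appears in \cite{HHR16} as well. Our contribution is to turn these moves into an induction step that applies to arbitrary predicates.

\subsubsection{The GHZ Game}

In the game $\GHZ$, the questions $(x,y,z)$ are uniform over the even parity class, and the answer bits must satisfy $a\oplus b\oplus c=x\lor y\lor z$.

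\begin{theorem}\label{thm:ghz}
For all $n\geq 1$, we have $\val(\GHZ^{\otimes n})\le 2^{-n/6}$.
\end{theorem}

\paragraph{Techniques:}
Exponential decay for this game was first proved by Braverman, Khot and Minzer \cite{BKM23}, and Braverman and Minzer \cite{BM26} have given another proof. We take from \cite{BKM23} the observation that the winning condition is a linear equation over $\Z_4$, and replace their additive combinatorics by a direct entropy computation. Combining conditionally independent copies with submodularity is a standard device, used in the entropic Balog--Szemer\'edi--Gowers theorem \cite{Tao10} and related to the counting arguments of \cite{KT99}.

\section{Overview}

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:split} proves the splitting lemma, and Section~\ref{sec:critical} uses it to determine the minimal counterexamples. Section~\ref{sec:ghz} treats the GHZ game, and Section~\ref{sec:main} concludes. Appendix~\ref{app} verifies three routine facts.

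\subsection{Splitting the Anti-Correlation Game}

In this example the questions are uniform over $\{011,101,110\}$, and the two players who are asked $1$ must give different bits. In particular, Alice and Bob may not both answer $0$ to the question $1$. In the repeated game, let $I$ be the set of coordinates where Bob is asked $1$ and answers $0$.

If $I$ is small, then outside $I$ the players are winning a harder game, in which Bob may not give this answer. We can afford a union bound over all small sets $I$.

If $I$ is large, then in order to win, Alice must avoid the same answer throughout $I$. Keep her input and resample the inputs of the others. By Cauchy--Schwarz, requiring a win on both samples at worst squares the probability. Now fix Bob's \emph{old} input, and with it $I$. His question $1$ is compatible with both of Alice's questions, so on $I$ the new sample has the full support of the game. There the players are again winning a harder game, this time one in which Alice may not answer $0$ to the question $1$.

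Both harder games accept fewer answers, so induction applies to them.

\section{Preliminaries}\label{sec:prelim}

\subsection{Entropy and Counting}

Logarithms are to base $2$, and $H$ is Shannon entropy. Besides the chain rule and subadditivity, we use \emph{submodularity}: if $R$ is a function of $U$ and also a function of $U'$, then
\begin{equation}\label{eq:submod}
H(R)\le H(U)+H(U')-H(U,U').
\end{equation}
This is a restatement of $H(U,U'\mid R)\le H(U\mid R)+H(U'\mid R)$.

For $0<\delta\le 1/2$, the set $[n]=\{1,\dots,n\}$ has at most $2^{h_2(\delta)n}$ subsets of size at most $\delta n$, where $h_2$ is the binary entropy function.

\subsection{Multiplayer Games}

A $k$-player game is a tuple $\mc G=(\mc X,\mc A,Q,V)$. Here $\mc X=\prod_j\mc X^j$ and $\mc A=\prod_j\mc A^j$ are the finite sets of question and answer tuples, $Q$ is a distribution on $\mc X$ with support $\mc S$, and $V\subseteq\mc S\times\mc A$ is the set of accepted pairs. A strategy consists of functions $f^j:\mc X^j\to\mc A^j$, and it wins on $x$ if $(x,(f^j(x^j))_j)\in V$. The value $\val(\mc G)$ is the maximum winning probability for $x\sim Q$. Thus $\val(\mc G)<1$ means that no strategy wins on all of $\mc S$.

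In $\mc G^{\otimes n}$ the questions $X_1,\dots,X_n$ are drawn independently from $Q$. Player $j$ sees $X^j=(X_1^j,\dots,X_n^j)$ and gives $n$ answers, and every coordinate must be accepted. Subscripts denote coordinates, and superscripts denote players or sets of players. We put $\val(\mc G^{\otimes 0})=1$.

\begin{definition}
A game $\mc G$ \emph{decays} if there is a \emph{rate} $\lambda\in(0,1)$ such that $\val(\mc G^{\otimes n})\le\lambda^n$ for all $n$.
\end{definition}

\subsection{Basic Properties of Repetition}

The following facts are standard; the last one goes back to \cite{FV02}. They are proved in Appendix~\ref{app}.

\begin{fact}\label{fact:restrict}
Suppose that the questions in the $n$ coordinates are independent, and that those in $J\subseteq[n]$ have distribution $Q$. Then any strategy wins $\mc G$ in all coordinates of $J$ with probability at most $\val(\mc G^{\otimes|J|})$.
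\end{fact}

\begin{fact}\label{fact:const}
If $\val(\mc G^{\otimes n})=O(\lambda^n)$ for some $\lambda\in(0,1)$, then $\mc G$ decays.
\end{fact}

\begin{fact}\label{fact:support}
Whether a game decays depends on $Q$ only through its support.
\end{fact}

\section{The Splitting Lemma}\label{sec:split}

In this section the number of players and the alphabets are arbitrary.

\begin{definition}
A \emph{pattern} $\sigma=(u,b)$ on a set $T$ of players specifies questions $u$ and answers $b$ for the players in $T$. A pair $(x,a)$ \emph{contains} $\sigma$ if $x^T=u$ and $a^T=b$. The game $\mc G\setminus\sigma$ is obtained by deleting from $V$ all pairs that contain $\sigma$.

For $j\notin T$, we say that $u$ \emph{leaves $j$ free} if every question that player $j$ receives with positive probability occurs together with $u$ in some point of $\mc S$.
\end{definition}

\begin{lemma}[Splitting]\label{lem:split}
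Let $\sigma=(u,b)$ be a pattern on $T$, and let $\tau$ be a pattern on a single player $j\notin T$. Suppose that $u$ leaves $j$ free and that no pair in $V$ contains both $\sigma$ and $\tau$. If $\mc G\setminus\sigma$ and $\mc G\setminus\tau$ decay, then $\mc G$ decays.
\end{lemma}

\begin{proof}
Define a distribution $Q'$ as follows. Draw player $j$'s question from $Q$ conditioned on $x^T=u$, and then draw the other questions from $Q$ conditioned only on player $j$'s question. Since $u$ leaves $j$ free, $Q'$ has support $\mc S$. By Fact~\ref{fact:support}, the game $\mc G\setminus\tau$ also decays under $Q'$. Let $\lambda$ be a common rate for $\mc G\setminus\sigma$ under $Q$ and $\mc G\setminus\tau$ under $Q'$. Choose $\delta\in(0,1/2)$ so small that $\rho:=2^{h_2(\delta)}\lambda^{1-\delta}<1$.

Fix a strategy for $\mc G^{\otimes n}$. Let $X\sim Q^{\otimes n}$, and let $W$ be the event that the strategy wins on $X$. Let $I$ be the set of coordinates in which the questions and answers on input $X$ contain $\sigma$. Note that $I$ is a function of $X^T$.

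\paragraph{Small $I$.}
If $W$ holds and $I=J$, then the players win $\mc G\setminus\sigma$ in every coordinate outside $J$. By Fact~\ref{fact:restrict} and a union bound,
\[ \Pr\big[W,\ |I|\le\delta n\big]\le\sum_{|J|\le\delta n}\lambda^{n-|J|}\le\rho^n. \]

\paragraph{Large $I$.}
Let $E$ be the event that $W$ holds and $|I|>\delta n$. Let $\tilde X$ be a conditionally independent copy of $X$ given $X^j$, so that $\tilde X^j=X^j$. Let $\tilde E$ be the event $E$ evaluated at $\tilde X$. By Cauchy--Schwarz,
\[ \Pr[E,\tilde E]=\E\big[\Pr[E\mid X^j]^2\big]\ge\Pr[E]^2. \]
Suppose that $E$ and $\tilde E$ both hold, and let $i\in I$, where $I$ is still defined from $X$. On input $X$, coordinate $i$ is accepted and contains $\sigma$, so it does not contain $\tau$. Player $j$ has the same input in $\tilde X$ and hence gives the same answers. So on input $\tilde X$, coordinate $i$ is accepted and does not contain $\tau$. In other words, on $\tilde X$ the players win $\mc G\setminus\tau$ in all coordinates of $I$.

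Now condition on any value of $X^T$ for which $|I|>\delta n$. This fixes $I$. The pairs $(X_i,\tilde X_i)$ are independent across $i$, and they remain so after conditioning. For $i\in I$ we have $X_i^T=u$, so $\tilde X_i$ has distribution $Q'$. Fact~\ref{fact:restrict} bounds the conditional probability of $E\cap\tilde E$ by $\lambda^{|I|}\le\lambda^{\delta n}$. Hence $\Pr[E]^2\le\lambda^{\delta n}$.

\medskip
Adding the two bounds gives $\Pr[W]\le\rho^n+\lambda^{\delta n/2}$, and Fact~\ref{fact:const} applies.
\end{proof}

Call a game \emph{critical} if it does not decay, but decays whenever $V$ is replaced by a proper subset. Call a pattern \emph{live} if some pair in $V$ contains it. If $\sigma$ is live in a critical game $\mc G$, then $\mc G\setminus\sigma$ decays. So the lemma has the following consequence.

\begin{corollary}\label{cor:glue}
In a critical game, let $\sigma=(u,b)$ be a live pattern on $T$, and let $\tau$ be a live pattern on a player $j\notin T$. If $u$ leaves $j$ free, then some pair in $V$ contains both $\sigma$ and $\tau$.
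\end{corollary}

\section{Critical Games}\label{sec:critical}

From now on there are three players and $\mc S\subseteq\{0,1\}^3$. Two players are \emph{tied} if the projection of $\mc S$ to their questions is $\{00,11\}$ or $\{01,10\}$. The goal of this section is the following statement.

\begin{proposition}\label{prop:critical}
Let $\mc G$ be a critical game with $\val(\mc G)<1$ and no tied players.
\begin{enumerate}[label=(\alph*)]
\item The support $\mc S$ is a parity class.
\item If the answers are binary, then after renaming questions and answers, $\mc S$ and $V$ are those of the GHZ game.
\end{enumerate}
\end{proposition}

The renaming of a player's answers may depend on that player's question. It does not affect the value of any repetition.

A \emph{variable} is a player together with a question that the player receives with positive probability. Each point $q\in\mc S$ uses three variables, and a strategy assigns an answer to each variable. An answer is \emph{live} for a variable if the corresponding one-player pattern is live.

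Every $q\in\mc S$ accepts some triple of answers, since otherwise $\val(\mc G^{\otimes n})\le(1-Q(q))^n$. Therefore every variable has a live answer. Call $q$ \emph{isolated} if no point of $\mc S$ differs from it in exactly one position.

\begin{claim}\label{claim:complete}
Let $q\in\mc S$. Any live answers for two variables of $q$ can be completed, by a live answer for the third, to a triple accepted at $q$. If $q$ is not isolated, then it accepts every triple of live answers.
\end{claim}

\begin{proof}
Consider two players $j$ and $\ell$. Either $q^j$ leaves $\ell$ free or $q^\ell$ leaves $j$ free. Indeed, otherwise both players have two possible questions, while neither $(q^j,1-q^\ell)$ nor $(1-q^j,q^\ell)$ occurs, so the players are tied. By Corollary~\ref{cor:glue}, live answers for any two variables of $q$ therefore form a live pattern.

If $q$ is isolated, then an accepted pair containing this pattern must have questions $q$, and it supplies the completion.

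If $q$ is not isolated, it has a neighbor in $\mc S$ that differs from it only at some player $j$. The other two questions of $q$ then leave $j$ free. Apply Corollary~\ref{cor:glue} to the live pattern on those two players and any live answer of player $j$. It shows that the triple is accepted at $q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:critical}]
(a) Suppose that every isolated point has a variable used by no other isolated point. Assign arbitrary live answers to all variables. Then, for each isolated point, change its private variable to a live answer that makes the point accept. These changes do not interfere with one another, and the non-isolated points accept all live triples. This contradicts $\val(\mc G)<1$.

So some isolated point $q$ shares each of its three variables with another isolated point. Such a point agrees with $q$ in one position and differs from it in the other two. Hence all four points of the parity class of $q$ lie in $\mc S$ and are isolated. The remaining points of the cube are their neighbors, so they are not in $\mc S$.

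\medskip
(b) Number the points of $\mc S$ as $q_0,q_1,q_2,q_3$ in any order. Any two points $q_r,q_s$ share exactly one variable $v_{rs}$, and the other two points do not use it.

Fix live answers for $v_{12}$ and $v_{13}$. We claim that some live answer for $v_{01}$ makes $q_1$ reject. To see this, give $v_{23}$ any live answer. By Claim~\ref{claim:complete} we can choose live answers for $v_{02}$, $v_{03}$ and $v_{01}$, in this order, to make $q_2$, $q_3$ and $q_0$ accept. Since $\val(\mc G)<1$, the point $q_1$ rejects.

The numbering was arbitrary. So at every point, live answers for any two variables have both an accepted and a rejected live completion. As the answers are binary, all answers are live, and flipping any one answer flips the referee's decision. Thus each $q$ accepts exactly the triples with $a\oplus b\oplus c=t(q)$, for some bit $t(q)$.

Rename questions so that $\mc S$ is the even parity class. Exchanging the two answers of $v_{rs}$ flips $t(q_r)$ and $t(q_s)$ and nothing else. We can therefore turn $t$ into any function on $\mc S$ whose sum has the same parity. The sum is not even, since $t=0$ gives a game of value $1$. So it is odd, and we can take $t(x,y,z)=x\lor y\lor z$.
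\end{proof}

\section{The GHZ Game}\label{sec:ghz}

\begin{proof}[Proof of Theorem~\ref{thm:ghz}]
Let $f,g,h$ be a strategy for $\GHZ^{\otimes n}$ with winning probability $\alpha>0$. Let $(X,Y,Z)$ be uniform over the $\alpha4^n$ inputs on which it wins. Reading bits as integers, define elements of $\Z_4^n$ by
\[ A=X+2f(X),\qquad B=Y+2g(Y),\qquad C=Z+2h(Z). \]
On the even parity class, $x+y+z=2(x\lor y\lor z)$ as integers. So the winning condition gives $A+B+C=0$. Each of $A,B,C$ is determined by its reduction modulo $2$, and thus has entropy at most $n$. Also, $H(A,B)=2n+\log\alpha$.

Let $(A',C')$ be a conditionally independent copy of $(A,C)$ given $B$. Then $A'+B+C'=0$, and $A',C'$ are also determined by their reductions modulo $2$. Put $L=H(A,A',B)$ and $m=H(A,C')$. By the chain rule,
\begin{equation}\label{eq:L}
L=2H(A,B)-H(B)\ge 3n+2\log\alpha.
\end{equation}

The following three random variables can each be written in two ways:
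\[ D=A-A'=C'-C,\qquad M=A-C'=A'-C,\qquad P=A+C'=D-B. \]
In each case, the four variables appearing in the two expressions determine $(A,A',B)$ and are determined by it, so their joint entropy is $L$. By \eqref{eq:submod},
\begin{align*}
H(D)&\le H(A,A')+H(C,C')-L\le 4n-L,\\
H(M)&\le H(A,C')+H(A',C)-L\le m+2n-L,\\
H(P)&\le H(A,C')+H(D,B)-L\le m+5n-2L,
\end{align*}
where the third line uses the first.

The pair $(P,M)$ determines $P+M=2A$ and $P-M=2C'$. These give $A$ and $C'$ modulo $2$, and hence $A$ and $C'$ themselves. Therefore $H(P,M)=m$.

On the other hand, $P$ and $M$ have the same reduction modulo $2$; call it $N$. Together with $A$, it determines $C'$ modulo $2$ and hence $C'$, so $H(N)\ge m-n$. A last application of \eqref{eq:submod} gives
\[ m-n\le H(N)\le H(P)+H(M)-H(P,M)\le m+7n-3L. \]
Thus $3L\le 8n$. By \eqref{eq:L} we get $9n+6\log\alpha\le 8n$, that is, $\alpha\le2^{-n/6}$.
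\end{proof}

\section{Three Players with Binary Questions}\label{sec:main}

\subsection{The Main Theorem}

Theorems~\ref{thm:intro} and~\ref{thm:intro-large} are both contained in the next statement.

\begin{theorem}\label{thm:main}
Let $\mc G$ be a 3-player game with questions in $\{0,1\}$ and $\val(\mc G)<1$. If its support is not a parity class, or if its answers are binary, then $\mc G$ decays.
\end{theorem}

\begin{proof}
Suppose that $\mc G$ does not decay.

If two players are tied, then each knows the other's input in every repetition of the game. Let one of them answer for both, and give the other a constant question and a single possible answer. This preserves $\val(\mc G^{\otimes n})$ for all $n$. Repeat until no players are tied; the process stops because a player with a constant question is tied to nobody. If any change was made, then the new support is not a parity class, so the hypothesis still holds.

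Next, replace $V$ by an inclusion-minimal subset for which the game does not decay. The resulting game is critical, has value less than $1$, and has the same support and answer sets. By Proposition~\ref{prop:critical}(a) the support is a parity class, so by hypothesis the answers are binary. By Proposition~\ref{prop:critical}(b), up to renaming, the game is the GHZ game under some distribution with the same support. It decays by Theorem~\ref{thm:ghz} and Fact~\ref{fact:support}, a contradiction.
\end{proof}

\subsection{Scope of the Argument}

Each use of Lemma~\ref{lem:split} weakens the rate, so the constant $c$ deteriorates quickly as the answer sets grow. Theorem~\ref{thm:main} says nothing about a parity class with larger answer sets, for which \cite{LLM26} gives a stretched exponential bound. It also does not subsume the separate theorem of \cite{GHMRZ22} on playerwise connected games, which allows more players and larger question sets.

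\appendix
\section{Proofs of the Preliminary Facts}\label{app}

\begin{proof}[Proof of Fact~\ref{fact:restrict}]
Fix the questions outside $J$. The answers in $J$ then form a strategy for $\mc G^{\otimes|J|}$, and the questions in $J$ still have distribution $Q^{\otimes|J|}$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:const}]
Playing $r$ blocks independently shows that $\val(\mc G^{\otimes n})^r\le\val(\mc G^{\otimes rn})\le K\lambda^{rn}$ for a constant $K$. Take $r$th roots and let $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:support}]
Suppose that the game decays with rate $\lambda$ under $Q'$, and that $Q$ has the same support. Write $Q=\gamma Q'+(1-\gamma)Q''$ with $\gamma\in(0,1)$ and $Q''$ a distribution. Sample $Q^{\otimes n}$ by putting each coordinate in a set $J$ independently with probability $\gamma$, and then using $Q'$ in $J$ and $Q''$ elsewhere. Conditioning on $J$ and applying Fact~\ref{fact:restrict} bounds the winning probability by $\E[\lambda^{|J|}]=(1-\gamma+\gamma\lambda)^n$.
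\end{proof}

\end{document}
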